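\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[The sign of the Gauss-Bonnet-Chern mass]{The positive mass conjecture for the Gauss-Bonnet-Chern mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Riemannian positive mass theorem says: {\it a complete asymptotically flat manifold of order greater than $\frac{n-2}2$, whose scalar curvature is integrable and nonnegative, has positive ADM mass unless it is the Euclidean space.} It is due to Schoen and Yau \cite{SY} in low dimensions and to Witten \cite{Wit} for spin manifolds. For arbitrary dimensions see \cite{SY2} and \cite{BW}. In this paper we decide whether the same is true for the higher order masses introduced by Ge, Wang and Wu \cite{GWW} and, independently, by Li and Nguyen \cite{LN}.

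We write $h=O_2(r^{-\tau})$ if $|h|+r|\partial h|+r^2|\partial^2h|=O(r^{-\tau})$, where $r=|x|$. A complete manifold $(\cM^n,g)$ is asymptotically flat (AF) of order $\tau$ if, outside a compact set, it is the exterior of a ball in $\R^n$ with $g-\delta=O_2(r^{-\tau})$. The Gauss-Bonnet curvatures are
\[
L_k=\frac1{2^k}\delta^{i_1\cdots i_{2k}}_{j_1\cdots j_{2k}}{R_{i_1i_2}}^{j_1j_2}\cdots{R_{i_{2k-1}i_{2k}}}^{j_{2k-1}j_{2k}}=P_{(k)}^{ijlm}R_{ijlm},
\]
where $P_{(k)}$ is obtained by omitting the last curvature factor. In particular $L_1=R$, and
\begin{equation}\label{L2}
L_2=|W|^2+8(n-2)(n-3)\sigma_2,
\end{equation}
where $W$ is the Weyl tensor and $\sigma_2$ is the second elementary symmetric function of the Schouten tensor.

\begin{defi}[\cite{GWW}]
Let $2k<n$, let $(\cM^n,g)$ be AF of order $\tau>\frac{n-2k}{k+1}$, and let $L_k$ be integrable. The Gauss-Bonnet-Chern mass is the geometric invariant
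\[
m_k=c(n,k)\lim_{r\to\infty}\int_{S_r}P_{(k)}^{ijlm}\partial_mg_{jl}\,\nu_i\,dS,\qquad c(n,k)=\frac{(n-2k)!}{2^{k-1}(n-1)!\,\omega_{n-1}}.
\]
\end{defi}

The model is the generalized Schwarzschild metric
\begin{equation}\label{Sch}
\Big(1-\frac{2m_0}{r^{\tau_k}}\Big)^{-1}dr^2+r^2d\Theta^2,\qquad \tau_k:=\frac{n-2k}{k},
\end{equation}
which has $L_k=0$ and $m_k=m_0^k$.

Extending the work of Lam \cite{Lam}, Ge, Wang and Wu proved that $L_k\ge0$ implies $m_k\ge0$ for graphs in $\R^{n+1}$. For graphs with a convex horizon $\Sigma$ they obtained the Penrose inequality
\begin{equation}\label{Pen}
m_k\ge\frac1{2^k}\Big(\frac{|\Sigma|}{\omega_{n-1}}\Big)^{\frac{n-2k}{n-1}}.
\end{equation}
In Problems 1--3 of \cite{GWW} they asked, for $k=2$:

\medskip
{\it Does $L_k\ge0$ imply $m_k\ge0$ on every AF manifold? Does $m_k=0$ characterize $\R^n$? Does \eqref{Pen} hold for every outer minimizing horizon?}
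\medskip

\noindent They conjectured affirmative answers, for the first two questions at least when $R\ge0$.

The later results that we know of all concern special classes of metrics. Graphs of higher codimension with flat normal bundle were treated by Li, Wei and Xiong \cite{LWX} and by de Sousa and Gir\~ao \cite{dSG}. Positivity and rigidity for metrics $e^{-2u}\delta$ on $\R^n$ with $L_1,\dots,L_k\ge0$ were proved in \cite{GWW2}. Li and Nguyen \cite{LN} announced positivity and rigidity for locally conformally flat ends on which $L_1,\dots,L_{k-1}\ge0$ and $L_k=0$. Recently Wang and Wei \cite{WW} obtained analogues for graphical and conformally flat half-manifolds.

Our main result is that the answer to all three questions is negative, for every $k$ with $2\le k<n/2$. This remains so if all the lower Gauss-Bonnet curvatures are required to be positive.

\begin{theo}[Every mass occurs]\label{thm1}
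Let $2\le k<n/2$ and $m\in\R$. There is a smooth AF metric $g$ of order $\tau_k$ on $\R^n$ such that $L_k$ is integrable,
\[
R=L_1>0,\quad L_2>0,\quad\dots,\quad L_k>0\quad\text{everywhere},\qquad m_k(g)=m.
\]
Moreover, $\sup(|g-\delta|+r|\partial g|)$ can be made arbitrarily small.
\end{theo}

Taking $m<0$ disproves positivity, and taking $m=0$ disproves rigidity.

\begin{theo}[Failure of the Penrose inequality]\label{thm2}
Let $2\le k<n/2$, $m\in\R$, $m_0>0$ and $r_1>r_0:=(2m_0)^{1/\tau_k}$. There is an AF metric $g$ of order $\tau_k$ on $\{r\ge r_0\}$ which equals \eqref{Sch} for $r\le r_1$, such that $L_1,\dots,L_{k-1}>0$, $L_k$ is nonnegative and integrable, and $m_k(g)=m$. The horizon $\Sigma=\{r=r_0\}$ is outermost and strictly outer minimizing.
\end{theo}

For $k=2$ the conjecture is nevertheless only just false. An arbitrarily small part of the Weyl term in \eqref{L2} restores positivity, on general manifolds.

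\begin{theo}[Positive Mass Theorem]\label{thm3}
Let $(\cM^n,g)$, $n\ge5$, be AF of order $\tau>\frac{n-4}3$ with $L_2$ integrable.
\begin{enumerate}
\item[(i)] If $\int|W|^2<\infty$, then $m_2\ge0$. This applies in particular if $L_2\ge\epsilon|W|^2$ near infinity for some $\epsilon>0$, and hence if $\sigma_2\ge0$ near infinity.
\item[(ii)] If $\partial\cM=\emptyset$, $R\ge0$ everywhere and $\sigma_2\ge0$ near infinity, then $m_2=0$ only if $(\cM,g)$ is the Euclidean space.
\end{enumerate}
\end{theo}

Thus the first two questions have affirmative answers for locally conformally flat manifolds with $R\ge0$ and $k=2$. The exponent in (i) is sharp: for $k=2$ the metrics of Theorem \ref{thm1} have $|W|=O(r^{-n/2})$, so $\int|W|^p<\infty$ for all $p>2$.

Finally, it was shown in \cite[Section 7]{GWW} that $R+\alpha L_2\ge0$ implies $m_{ADM}\ge0$ for graphs. This does not extend to general metrics either.

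\begin{theo}\label{thm4}
For every $n\ge5$ and $\alpha\ne0$ there is an AF metric of order $n-2$ on $\R^n$ such that $R+\alpha L_2$ is positive and integrable, and $m_{ADM}<0$.
\end{theo}

The counterexamples have two ingredients. The first is an explicit end of arbitrary mass. It can be joined to \eqref{Sch} so that $L_1,\dots,L_{k-1}$ stay positive and $L_k$ becomes only slightly negative. The second is a superposition of $k+1$ rapidly oscillating waves in resonance. Since $L_j$ is of degree $j$ in the curvature, the waves can be arranged so that they raise $L_k$ and leave $L_1,\dots,L_{k-1}$ almost unchanged. The use of oscillations goes back to Nash \cite{Nash}. For the scalar curvature, Lohkamp \cite{Loh} showed that local deformations can lower it at will, and Aliouane, Rifford and Theilli\`ere \cite{ART} gave a proof by oscillations. Here the deformation goes in the opposite direction, which the positive mass theorem forbids when $k=1$.

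Section 2 fixes the algebraic notation. The ends are constructed in Section 3 and the waves in Section 4. We prove Theorems \ref{thm1} and \ref{thm2} in Section 5, Theorem \ref{thm3} in Section 6 and Theorem \ref{thm4} in Section 7. Section 8 lists some remaining problems.

\section{Gauss-Bonnet curvatures and double forms}

We use double forms, as in Labbi \cite{Lab}. A $(p,p)$-form is a section of $\Lambda^p\otimes\Lambda^p$. The product
\[
(\alpha\otimes\beta)(\alpha'\otimes\beta')=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta')
\]
of such forms is commutative. Symmetric $2$-tensors are $(1,1)$-forms, and {\it their products and powers are always taken in this algebra}. For $1$-forms we put $\xi^2=\xi\otimes\xi$ and $\xi\odot\zeta=\frac12(\xi\otimes\zeta+\zeta\otimes\xi)$. Note that $\xi^2Z=0$ whenever $Z$ is divisible by $\xi$ in one of its two factors.

A metric $g$ turns a $(p,p)$-form $Z$ into an endomorphism of $\Lambda^p$, whose trace is denoted by $\tr_gZ$. In dimension $d$, and for a symmetric $2$-tensor $B$,
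\begin{equation}\label{alg}
\tr_g(gZ)=(d-p)\tr_gZ,\qquad \tr_gB^p=p!\,\sigma_p(B).
\end{equation}
The trace is multiplicative on forms which live on orthogonal subspaces. The symbols $\tr$ and $\nabla$ without decoration refer to $\delta$.

Let $\Omega(g)=\frac12R_{ijlm}\,dx^i\wedge dx^j\otimes dx^l\wedge dx^m$, with the sign for which $\Omega=g^2$ on the unit sphere. Then $L_j=\tr_g\Omega^j$. The usual formula for the curvature in terms of a background metric $\bar g$ reads
\begin{equation}\label{exp}
\begin{split}
\Omega(\bar g+h)&=\Omega(\bar g)+\Omega'_{\bar g}(h)+(\bar g+h)^{-1}*\bar\nabla h*\bar\nabla h,\\
\Omega'_{\bar g}(h)&=-\sum_{i,j}(dx^i\otimes dx^j)\,\bar\nabla_i\bar\nabla_jh+Rm(\bar g)*h,
\end{split}
\end{equation}
where $*$ stands for universal linear combinations of contractions. We also need the first variation formula \cite{Lov,Lab}: on a closed manifold,
\begin{equation}\label{var}
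\frac d{dt}\int L_k(g_t)\,dV_{g_t}=\frac12\int\tr_{g_t}\big(\partial_tg_t\;\Omega(g_t)^k\big)\,dV_{g_t}.
\end{equation}

Set $\dot\Omega=\Omega'_\delta$ and $Q_j(h)=\tr\dot\Omega(h)^j$. For functions $u,v$, formula \eqref{exp} gives
\begin{equation}\label{lin}
\dot\Omega(v\delta)=-\nabla^2v\;\delta,\qquad \dot\Omega(du\odot dv)=\nabla^2u\,\nabla^2v.
\end{equation}
It also shows that, at a point where $|h|+r|\partial h|+r^2|\partial^2h|\le\epsilon\le\frac12$,
\begin{equation}\label{err}
L_j(\delta+h)=Q_j(h)+O(\epsilon^{j+1}r^{-2j}).
\end{equation}

\begin{lemm}\label{mass}
Let $g$ be AF of order $\tau>\frac{n-2k}{k+1}$ with $L_k$ integrable. Let $h$ be a smooth symmetric $2$-tensor on $\R^n$ with $g-\delta-h=O_2(r^{-2\tau})$. Then
\[
m_k(g)=\frac{c(n,k)}2\lim_{r\to\infty}\int_{B_r}Q_k(h)\,dx.
\]
\end{lemm}

\begin{proof}
Define $\dot P$ like $P_{(k)}$, but with $\delta$ and the linearized curvature of $h$. It has the symmetries of a curvature tensor, and $\partial_i\dot P^{ijlm}=0$ by the linearized Bianchi identity. Hence $Q_k(h)=2\partial_i(\dot P^{ijlm}\partial_mh_{jl})$. The vector field in parentheses differs from $P_{(k)}^{ijlm}\partial_mg_{jl}$ by $O(r^{-(k+1)\tau-2k+1})=o(r^{1-n})$.
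\end{proof}

\section{Ends with arbitrary mass}

From now on $2\le k<n/2$. Let $\Pi=\delta-dr^2$. For a symmetric $2$-tensor $B$ tangent to the coordinate spheres we put
\[
p_j(B)=\binom{n-1}j^{-1}\sigma_j(B),\qquad S_B=B\,(\Pi-\tau_k\,dr^2).
\]
If $F$ is smooth and homogeneous of degree one on $\R^n\setminus\{0\}$, then $B_F:=r\nabla^2F$ is such a tensor, and its Cartesian components are homogeneous of degree zero.

\begin{lemm}\label{end}
For smooth functions $\mu(r)$ and $\eta(r)$ let
\[
\gamma=r^{-\tau_k}\,dr\odot\big(\mu\,dr+\eta\,(dF-dr)\big),\qquad B=\mu\Pi+\eta(B_F-\Pi).
\]
Then $r^{n/k}\dot\Omega(\gamma)=S_B+(r\partial_rB)\,dr^2$, and for $1\le j\le k$
\begin{equation}\label{Qj}
Q_j(\gamma)=\frac{(n-1)!}{(n-2j)!}\,r^{-jn/k}\Big(r\partial_r+n-\frac{jn}k\Big)p_j(B).
\end{equation}
\end{lemm}

\begin{proof}
If $u=u(r)$ and $u'=\eta r^{-\tau_k}$, then $r^{\tau_k+1}\nabla^2u=\eta(\Pi-\tau_kdr^2)+r\eta'dr^2$. Since $B_r=\Pi$ for the function $r$, and $\tau_k+2=n/k$, the first claim follows from \eqref{lin} by linearity. As the square of $dr^2$ vanishes,
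\[
r^{jn/k}Q_j(\gamma)=\tr(B^j\Pi^j)+(r\partial_r-j\tau_k)\tr(B^j\Pi^{j-1}).
\]
By \eqref{alg} in dimension $n-1$ we have $\tr(B^j\Pi^{j-1})=\frac{(n-1)!}{(n-2j)!}p_j(B)$, and $\tr(B^j\Pi^j)$ is $n-2j$ times this quantity.
\end{proof}

The same computation gives the algebraic identity
\begin{equation}\label{SB}
\tr S_B^j=\frac{(n-1)!}{(n-2j)!}\,(n-2j-j\tau_k)\,p_j(B),
\end{equation}
whose proof does not use the value of $\tau_k$.

\begin{defi}
We call $B$ admissible if at each point its eigenvalues are $\psi,\dots,\psi,(1-\beta)\psi$ with $\psi>0$ and $0\le\beta<\frac{n-2}{k-1}$.
\end{defi}

If $B$ is admissible, so is every nontrivial nonnegative linear combination of $B$ and $\Pi$.

\begin{lemm}\label{adm}
If $B$ is admissible, then $p_j(B)>0$ and $\tr S_B^j>0$ for $j<k$, and $\tr S_B^k=0$. Moreover $\tr(S_B^{k-1}\xi^2)>0$ for every covector $\xi\ne0$.
\end{lemm}

\begin{proof}
We have $p_j(B)=\psi^j(1-\frac{j\beta}{n-1})$, so the first claims follow from \eqref{SB}. The quadratic form $\xi\mapsto\tr(S_B^{k-1}\xi^2)$ is diagonal in an orthonormal basis consisting of $dr$ and eigenvectors of $B$. Its value at a unit covector $\xi$ is the trace of the restriction of $S_B^{k-1}$ to $\xi^\perp$. For $\xi=dr$ this is a positive multiple of $p_{k-1}(B)$. For a tangential eigenvector we use \eqref{SB} in one dimension less. As $n-1-2(k-1)-(k-1)\tau_k=1+\tau_k$, we obtain a positive multiple of either $\psi^{k-1}$ or $\psi^{k-1}\big(1-\frac{(k-1)\beta}{n-2}\big)$.
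\end{proof}

\begin{prop}\label{any}
For every $c\in\R$ there is an $F$, depending only on $r$ and $x_n$, such that $B_F$ is admissible and the mean value of $p_k(B_F)$ over the unit sphere is $c$.
\end{prop}

\begin{proof}
Since $p_k(\Pi)=1$, it suffices to find an $F$ with negative mean value. Nonnegative combinations of $F$ and $r$ then give all values. Because $2k<n$, we can fix $b$ with
\[
\frac nk<b<\frac{n-2}{k-1}.
\]
Let $z=x_n/r$, $y=1-z^2$ and $0<q<1$. Define $F=r\,w(z)$ by
\[
w''=-bq(1-qz^2)^{-b/2-1},\qquad w(0)=1,\quad w'(0)=0.
\]
On the unit sphere $B_F=(w-zw')\Pi+w''dz^2$ and $|dz|^2=y$. Hence $B_F$ is admissible, with
\[
\psi=w-zw'=(1-qz^2)^{-b/2},\qquad \beta=\frac{bqy}{1-qz^2}\in[0,b].
\]
With $\Phi=\psi^k$ we have $p_k(B_F)=\Phi-\frac{y\Phi'}{(n-1)z}$. Differentiation shows that
\[
(n-1)\,y^{\frac{n-3}2}p_k(B_F)=\frac{y^{\frac{n-1}2}}{z^2}\big(y^{-\frac n2}-\Phi\big)+\frac d{dz}\,\frac{y^{\frac12}-y^{\frac{n-1}2}\Phi}{z}.
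\]
The last fraction is smooth at $z=0$ and vanishes at $z=\pm1$. So the mean value of $p_k(B_F)$ is a positive multiple of
\[
\int_{-1}^1\frac{y^{\frac{n-1}2}}{z^2}\Big(y^{-\frac n2}-(1-qz^2)^{-\frac{kb}2}\Big)dz.
\]
As $q\uparrow1$, the integrand decreases to a negative function, since $kb>n$. By monotone convergence the integral is negative for $q$ close to $1$.
\end{proof}

\section{Raising the Gauss-Bonnet curvature}

Write $\R^n=(\R^2)^k\times\R^{n-2k}$, and let $G=O(2)^k$ act on the first $2k$ coordinates. Let $(\varrho_a,\varphi_a)$ be polar coordinates in the $a$-th plane, and $\varrho=(\varrho_1,\dots,\varrho_k)$. We call the sets $\{\varrho_a=0\}$ the axes. Throughout this section $\cA=\{1\le r\le r_*\}$ is a compact annulus, $s$ is a large parameter, and
\[
\e=s^{6-4k},\qquad \lambda=s^5.
\]
The symbol $o(1)$ refers to uniform convergence on $\cA$ as $s\to\infty$.

\begin{lemm}\label{wave}
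There is a trigonometric polynomial $\Psi$ on $\R^k/2\pi\mathbb Z^k$, with mean value $\bar\Psi=k!/2^k$, which has the following property. Let $\gamma_s$ and $\gamma_\infty$ be smooth $G$-invariant symmetric $2$-tensors on $\cA$ with $\|\gamma_s\|_{C^2}=O(1)$ and $\|\gamma_s-\gamma_\infty\|_{C^1}=O(s^{-2})$. Let $\chi$ be a smooth $G$-invariant function which vanishes near the axes and near $\partial\cA$. Then there are smooth symmetric $2$-tensors $h_s$, supported in the support of $\chi$ and with $\|h_s\|_{C^1}\to0$, such that $g=\delta+\e(\gamma_s+h_s)$ satisfies
\begin{align*}
\e^{-j}L_j(g)&=Q_j(\gamma_s)+o(1)\qquad(1\le j<k),\\
\e^{-k}L_k(g)&=Q_k(\gamma_s)+\chi^{k+1}\Psi(\lambda\varrho)+o(1).
\end{align*}
\end{lemm}

\begin{proof}
Put $e_a=\varrho_a\,d\varphi_a$ for $1\le a\le k$, and $e_0=e_{k+1}=dx_n$. The $2k+1$ forms $d\varrho_1,\dots,d\varrho_k,e_0,\dots,e_k$ are orthonormal. The polarizations of the waves are
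\[
A_0=2(-1)^ke_0\odot e_1,\qquad A_a=2e_a\odot e_{a+1}\quad(1\le a\le k).
\]
Their phases are the linear functions
\[
\theta_a(y)=y_{a+1}-y_a\quad(0\le a\le k),\qquad y\in\R^k,\quad y_0=y_{k+1}=0.
\]
We have $\theta_0+\dots+\theta_k=0$, and any $k$ of the phases form a basis of the integer linear forms. Also
\begin{equation}\label{A2}
A_a^2=-2(e_a\wedge e_{a+1})\otimes(e_a\wedge e_{a+1}).
\end{equation}
For $1\le a\le k$, the reflection $e_a\mapsto-e_a$ changes the signs of $A_{a-1}$ and $A_a$ and fixes the other polarizations. This gives the following {\it parity rule}: a scalar expression which is invariant under these reflections, and homogeneous of degree $d_a$ in $A_a$ for each $a$, vanishes unless $d_0,\dots,d_k$ are all even or all odd.

\medskip
\noindent{\bf Step 1. The periodic model.} Regard $dy_1,\dots,dy_k,e_0,\dots,e_k$ as parallel orthonormal forms on a flat $n$-torus, and let $w=\sum_a\cos\theta_a(y)\,A_a$. By \eqref{exp},
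\[
\Omega(\delta+tw)=tR_*+t^2N_*+O(t^3),\qquad R_*=\sum_a\cos\theta_a\;d\theta_a^2\,A_a,\qquad N_*=\nabla w*\nabla w.
\]
Each summand of $R_*$ has square zero, so
\[
R_*^k=k!\,dy_1^2\cdots dy_k^2\,\sum_{b}\prod_{a\ne b}\cos\theta_a\,A_a.
\]
The parity rule gives $\tr R_*^k=0$. Hence $L_k(\delta+tw)=t^{k+1}\Psi(y)+O(t^{k+2})$, where
\begin{equation}\label{Psi}
\Psi:=k\tr(R_*^{k-1}N_*)+\frac d{dt}\Big|_{t=0}\tr_{\delta+tw}R_*^k
\end{equation}
is a trigonometric polynomial. By \eqref{var}, $(k+1)\bar\Psi$ is the mean value of $\frac12\tr(wR_*^k)$. Since $k\ge2$, the parity rule leaves only the terms containing each $A_a$ once:
\[
\tr(wR_*^k)=(k+1)!\,\tr(A_0\cdots A_k)\prod_{a=0}^k\cos\theta_a.
\]
By \eqref{alg}, $\tr(A_0\cdots A_k)$ is the coefficient of $t_0\cdots t_k$ in the determinant of the $(k+1)\times(k+1)$ matrix $\sum t_aA_a$. Exactly two permutations contribute. They are $(k+1)$-cycles, whose sign cancels the sign in $A_0$, so the coefficient is $2$. The product of the cosines has mean value $2^{-k}$. Thus $\bar\Psi=k!/2^k$.

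\medskip
\noindent{\bf Step 2. The expansion.} From now on $w,R_*,N_*$ are evaluated at $y=\lambda\varrho$, with $d\varrho_a$ in place of $dy_a$. We write $\theta_a$ for $\theta_a(\varrho)$, and $\xi_a=d\theta_a$. Let $\bar g=\delta+\e\gamma_s$ and
\[
h_s=\sum_{a=0}^kf_aA_a,\qquad f_a=s^{-6}\chi\cos(\lambda\theta_a)+s^{-13}\chi\,u_a(x,\lambda\varrho).
\]
Here $u_a=0$ if $k\ge3$. If $k=2$, then $u_a(x,y)$ is a trigonometric polynomial in $y$ whose coefficients are smooth, $G$-invariant and independent of $s$. It will be chosen in Step 3. Clearly $\|h_s\|_{C^1}=O(s^{-1})$.

Put $\bar\Omega=\e^{-1}\Omega(\bar g)=\dot\Omega(\gamma_s)+O(\e)$, which is bounded, and $R_a=\Omega'_{\bar g}(f_aA_a)$. By \eqref{exp} we have $\e^{-1}\Omega(g)=\bar\Omega+\sum R_a+N$, where
\begin{gather*}
\bar\Omega+\sum R_a=s^4\big(\chi R_*+o(1)\big),\qquad N=s^{4-4k}\big(\chi^2N_*+o(1)\big),\\
g-\bar g=s^{-4k}\big(\chi w+o(1)\big).
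\end{gather*}
We expand $\tr_g(\bar\Omega+\sum R_a+N)^j$ in $N$ and in $g-\bar g$. Comparison with \eqref{Psi} yields
\begin{equation}\label{main}
\e^{-j}L_j(g)=\tr_{\bar g}\Big(\bar\Omega+\sum R_a\Big)^j+
\begin{cases}O(s^{4(j-k)}),&j<k,\\ \chi^{k+1}\Psi(\lambda\varrho)+o(1),&j=k.\end{cases}
\end{equation}

At a point $p$ off the axes, the reflection $\varphi_a\mapsto2\varphi_a(p)-\varphi_a$ belongs to $G$, fixes $p$ and reverses $e_a$. It preserves $\bar g$ and all the functions $f_b$. So the parity rule applies exactly to each term $\tr_{\bar g}(\bar\Omega^iR_0^{d_0}\cdots R_k^{d_k})$ in \eqref{main}. As $\sum d_a\le k$, the $k+1$ exponents cannot all be odd. Therefore only products of $\bar\Omega$ and of the squares $R_a^2$ survive. The term without squares is $Q_j(\gamma_s)+o(1)$. It remains to show that the other terms add up to $o(1)$.

\medskip
\noindent{\bf Step 3. The squares.} Suppose first that $u_a=0$. Then \eqref{exp} gives
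\[
R_a=s^4\chi\cos(\lambda\theta_a)\,\xi_a^2A_a+s^{-1}\sin(\lambda\theta_a)\big(\chi\,\bar\nabla^2\theta_a\,A_a+Z_a\big)+O(s^{-6}).
\]
Here $Z_a$ collects the terms in which one derivative falls on the cosine and the other on $\chi A_a$. It is bounded, and $\xi_a^2Z_a=0$. Hence
\[
R_a^2=s^3\chi^2\sin(2\lambda\theta_a)\,\xi_a^2A_a^2\,\bar\nabla^2\theta_a+O(s^{-2}).
\]
Since $\nabla^2\varrho_b=\varrho_b^{-1}e_b^2$, our choice of phases and \eqref{A2} imply $A_a^2\,\nabla^2\theta_a=0$. Moreover
\[
\bar\nabla^2\theta_a-\nabla^2\theta_a=\e\big(\nabla\gamma_\infty*\xi_a+O(s^{-2})\big).
\]
If $k\ge3$, then $\e s^3\le s^{-3}$. Thus $R_a^2=O(s^{-2})$, and the proof is complete.

Let $k=2$, so that $\e s^3=s$. The only remaining term occurs for $j=2$, and it equals
\begin{equation}\label{rest}
\sum_a\tr_{\bar g}R_a^2=s\chi^2\sum_ac_a(x)\sin(2\lambda\theta_a)+o(1),
\end{equation}
with $G$-invariant functions $c_a$ that are smooth off the axes and independent of $s$. We cancel it with the $u_a$. Let $\ell$ be an integer linear form on $\R^2$, and write $\ell$ also for $\ell(\varrho)$. A summand $c(x)\sin\ell(y)$ of $u_a$ adds $s^{-3}\chi c\sin(\lambda\ell)\,d\ell^2A_a+O(s^{-8})$ to $R_a$. By \eqref{A2} it adds
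\[
-4s\chi^2c\,|\xi_a\wedge d\ell|^2\cos(\lambda\theta_a)\sin(\lambda\ell)+o(1)
\]
to \eqref{rest}. The contributions of different summands add up, with an error $o(1)$. So it suffices to write each $\sin2\theta_b$ as a linear combination of products $\cos\theta_a\sin\ell$ in which $\ell$ is not a multiple of $\theta_a$. Since $\theta_2=-\theta_0-\theta_1$, we have
\[
\sin2\theta_0=\cos\theta_2\sin(\theta_0-\theta_1)+\cos\theta_1\sin(2\theta_0-\theta_1)-\cos\theta_0\sin(\theta_0-2\theta_1).
\]
This identity and its cyclic permutations are of the required form.
\end{proof}

The term $\chi^{k+1}\Psi(\lambda\varrho)$ is positive only on average, and it is absent near the axes. A conformal perturbation removes both defects. Near the axes we use a logarithmic cutoff, as in Gromov's local flexibility lemma (see \cite{BH}).

\begin{lemm}\label{corr}
Let $E$ be a smooth $G$-invariant symmetric $2$-tensor on $\cA$ with $\Lambda^{-1}\delta\le E\le\Lambda\delta$. Let $f=f_0^{k+1}$, where $f_0\ge0$ is smooth, radial and zero near $\partial\cA$, and let $\kappa>0$. Then there are a function $\chi$ as in Lemma \ref{wave} and smooth $G$-invariant functions $v_s,v_\infty$, supported in the support of $f$, such that $\|v_s-v_\infty\|_{C^1}=O(s^{-5})$ and, for large $s$,
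\[
|\nabla^2v_s|\le C(n,k,\Lambda)f+\kappa,\qquad -\langle E,\nabla^2v_s\rangle+\chi^{k+1}\Psi(\lambda\varrho)\ge f-\kappa.
\]
\end{lemm}

\begin{proof}
It is enough to obtain errors $O(\kappa)$ for small $\kappa$. Choose a smooth $\upsilon:[0,\infty)\to[0,1]$ which equals $1$ near $0$, vanishes on $[\kappa,\infty)$ and satisfies $|t\upsilon'(t)|\le\kappa$. Set
\[
v_\infty=\Lambda f\sum_{a=1}^k\int_{\varrho_a}^\infty t\,\upsilon(t)\,dt.
\]
This function is smooth, and $-\nabla^2v_\infty=\Lambda f\sum_a\upsilon(\varrho_a)(d\varrho_a^2+e_a^2)+O(\kappa)$.

Choose a smooth $G$-invariant function $\vartheta$ with values in $[0,1]$ which vanishes near the axes and equals $1$ wherever all $\upsilon(\varrho_a)<1$. Put $\chi=\bar\Psi^{-1/(k+1)}\vartheta f_0$. Dividing the Fourier coefficients of $\Psi$ by the symbol, we find a trigonometric polynomial $V(x,y)$ in $y$, with coefficients bounded by $C(n,k,\Lambda)$, such that
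\[
\sum_{a,b}E(d\varrho_a,d\varrho_b)\,\partial_{y_a}\partial_{y_b}V=\Psi-\bar\Psi.
\]
Let $v_s=v_\infty+\lambda^{-2}\chi^{k+1}V(x,\lambda\varrho)$. The bounds on $v_s-v_\infty$ and on $\nabla^2v_s$ are immediate. Finally,
\[
-\langle E,\nabla^2v_s\rangle+\chi^{k+1}\Psi(\lambda\varrho)\ge f\Big(\sum_a\upsilon(\varrho_a)+\vartheta^{k+1}\Big)-O(\kappa)-o(1),
\]
and the expression in parentheses is at least $1$.
\end{proof}

The point of the next result is that $c_0$ does not depend on the annulus.

\begin{prop}\label{gain}
For every $\Lambda\ge1$ there is $c_0=c_0(n,k,\Lambda)>0$ with the following property. Let $\gamma$ be a smooth $G$-invariant symmetric $2$-tensor on $\cA$. Suppose that $S=r^{n/k}\dot\Omega(\gamma)$ satisfies
\begin{equation}\label{hyp}
|S|\le\Lambda,\qquad \tr S^j\ge\Lambda^{-1}\ \ (1\le j<k),\qquad \tr(S^{k-1}\xi^2)\ge\Lambda^{-1}|\xi|^2,
\end{equation}
and that $\tr S^k\ge-c_0$ on $\cA$ and $\tr S^k>0$ on $\partial\cA$. Let $\bar g_\e$ be smooth $G$-invariant metrics with $\|\bar g_\e-\delta-\e\gamma\|_{C^2}=O(\e^2)$. Then for small $\e$ there is a smooth metric $g_\e$, equal to $\bar g_\e$ near $\partial\cA$, such that $\|g_\e-\delta\|_{C^1}=O(\e)$ and $L_1(g_\e),\dots,L_k(g_\e)>0$ on $\cA$.
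\end{prop}

\begin{proof}
Define $E$ by
\[
\langle E,H\rangle=k\tr(S^{k-1}H\delta)=k(n-2k+1)\tr(S^{k-1}H).
\]
By \eqref{hyp} it is positive definite, with bounds depending only on $n,k,\Lambda$. Let $\zeta$ be a radial cutoff with values in $[0,1]$ which vanishes near $\partial\cA$ and equals $1$ on $\{\tr S^k\le0\}$. For $c_0\le1$, apply Lemma \ref{corr} with $f=4c_0r^{-n/k}\zeta^{k+1}$. With $H=-r^{n/k}\nabla^2v_s$ we get
\[
r^{n/k}\dot\Omega(\gamma+v_s\delta)=S+H\delta,\qquad |H|\le Cc_0\zeta^{k+1}+O(\kappa).
\]
Here and below $C=C(n,k,\Lambda)$. Now apply Lemma \ref{wave} to $\gamma_s=\e^{-1}(\bar g_\e-\delta)+v_s\delta$ and $\gamma_\infty=\gamma+v_\infty\delta$, with $r^{(n/k-n)/(k+1)}\chi$ in place of $\chi$. The resulting metric $g_\e$ satisfies
\begin{align*}
r^{jn/k}\e^{-j}L_j(g_\e)&\ge\Lambda^{-1}-Cc_0-O(\kappa)-o(1)\qquad(j<k),\\
r^n\e^{-k}L_k(g_\e)&\ge\tr S^k+\langle E,H\rangle-C|H|^2+r^{n/k}\chi^{k+1}\Psi(\lambda\varrho)-o(1)\\
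&\ge\tr S^k+(4c_0-Cc_0^2)\zeta^{k+1}-O(\kappa)-o(1).
\end{align*}
Fix $c_0$ with $Cc_0\le(2\Lambda)^{-1}$. The continuous function $\tr S^k+2c_0\zeta^{k+1}$ is positive on the compact set $\cA$. So all right-hand sides are positive if we take first $\kappa$ small and then $s$ large.
\end{proof}

\section{Counterexamples to the positive mass and Penrose conjectures}

\noindent{\it Proof of Theorems \ref{thm1} and \ref{thm2}.} Given $c\in\R$, take $F$ from Proposition \ref{any}. It is $G$-invariant. Fix a smooth $\eta_0:\R\to[0,1]$ which equals $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$. For $T\ge4$ let
\[
\eta(r)=\eta_0\Big(\frac{\log r}T\Big),\qquad \mu(r)=1-\frac{r^{-\tau_k}}T\quad\text{for }r\ge1.
\]
We shall extend $\mu$ to $r<1$ in Step 3. Consider
\[
\bar g_\e=\frac{dr^2}{1-\e\mu r^{-\tau_k}}+r^2d\Theta^2+\e\,\eta\,r^{-\tau_k}\,dr\odot(dF-dr).
\]
With $\gamma$ and $B$ as in Lemma \ref{end}, we have $\bar g_\e=\delta+\e\gamma+\e^2O_2(r^{-2\tau_k})$ on $\{r\ge1\}$.

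\medskip
\noindent{\bf Step 1. The region $r\ge1$.} The tensors $B_0=(1-\eta)\Pi+\eta B_F$ lie in a compact family of admissible tensors which does not depend on $T$. Both $B-B_0$ and $r\partial_rB$ are $O(1/T)$, so
\[
S=r^{n/k}\dot\Omega(\gamma)=S_{B_0}+O(1/T).
\]
By Lemma \ref{adm} there is a constant $\Lambda$ such that, for all large $T$, conditions \eqref{hyp} and $p_{k-1}(B)\ge\Lambda^{-1}$ hold on $\{r\ge1\}$. The same lemma gives $\tr S^k=O(1/T)$. Fix $T$ so large that also $\tr S^k\ge-c_0(n,k,\Lambda)$.

At $r=1$ and for $r\ge e^T$ we have $r\partial_rB=\tau_kT^{-1}r^{-\tau_k}\Pi$. There \eqref{Qj} gives
\begin{equation}\label{tail}
\tr S^k=\frac{(n-1)!}{(n-2k)!}\,\frac{k\tau_k}{T}\,r^{-\tau_k}p_{k-1}(B)>0.
\end{equation}
So Proposition \ref{gain} applies on $\cA=\{1\le r\le e^T\}$. Let $g_\e$ be the metric it provides, extended by $\bar g_\e$ outside $\cA$. For $r\ge e^T$, estimate \eqref{err} shows that
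\[
r^{jn/k}\e^{-j}L_j(g_\e)=\tr S^j+O(\e r^{-\tau_k}).
\]
By \eqref{hyp} and \eqref{tail}, for small $\e$ the curvatures $L_1,\dots,L_k$ are therefore positive on all of $\{r\ge1\}$. The metric is AF of order $\tau_k$, and $L_k=O(r^{-n-\tau_k})$ is integrable.

\medskip
\noindent{\bf Step 2. The mass.} Apply Lemma \ref{mass} with $h=\e\eta r^{-\tau_k}dr\odot dF$. Formula \eqref{Qj}, with $\mu$ replaced by $\eta$, gives
\[
Q_k(h)=\e^k\frac{(n-1)!}{(n-2k)!}\,r^{1-n}(\eta^k)'\,p_k(B_F).
\]
Integrating, we obtain $m_k(g_\e)=(\e/2)^kc$.

\medskip
\noindent{\bf Step 3. The region $r\le1$.} Here the metric is $(1-\phi)^{-1}dr^2+r^2d\Theta^2$ with $\phi=\e\mu r^{-\tau_k}$. Its tangential and radial sectional curvatures are $\phi/r^2$ and $\phi'/2r$. Hence
\begin{equation}\label{rad}
L_j=\frac{(n-1)!}{(n-2j)!}\,\e^jr^{1-n}\big(r^{n-jn/k}\mu^j\big)'.
\end{equation}

For Theorem \ref{thm1}, extend $\mu$ so that $\mu'>0$ on $(0,1]$ and $\mu=r^{\tau_k+2}$ near $0$. For small $\e$ we get a smooth metric on $\R^n$ with constant positive curvature near the origin. By \eqref{rad} and Step 1, $L_1,\dots,L_k>0$ everywhere. Also $|g_\e-\delta|+r|\partial g_\e|=O(\e)$. Multiplying all lengths by $\rho$ preserves these properties and multiplies $m_k$ by $\rho^{n-2k}$. Taking $c=\operatorname{sign}m$ and rescaling, we obtain the mass $m$.

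For Theorem \ref{thm2}, take $c=m/(2m_0)^k$ and extend $\mu$ so that $\mu'\ge0$ and $\mu=\frac12$ for $r\le\frac12$. By \eqref{rad}, $L_j>0$ for $j<k$ and $L_k\ge0$. For $r\le\frac12$ the metric is \eqref{Sch} with parameter $\e/4$, and we cut it off at its horizon. Multiply all lengths by $\rho=(4m_0/\e)^{1/\tau_k}$. The mass becomes $m$. The metric becomes \eqref{Sch} with parameter $m_0$ for $r\le\rho/2$, and $\rho/2>r_1$ for small $\e$.

All coordinate spheres outside $\Sigma$ have positive mean curvature. This is clear in the rotationally symmetric part, and elsewhere it follows from $|g-\delta|+r|\partial g|=O(\e)$. By the maximum principle $\Sigma$ is the only closed minimal hypersurface. The divergence theorem, applied to the unit normal field of the spheres, shows that it is strictly outer minimizing. \qed

\section{Positive mass theorem for the $\sigma_2$-curvature}

\noindent{\it Proof of Theorem \ref{thm3}.} The second sentence of (i) follows from the first, by \eqref{L2} and the integrability of $L_2$. So in both parts $\int|W|^2<\infty$. We may assume $\tau<n-2$. Let $h$ be smooth on $\R^n$ and equal to $g-\delta$ near infinity. Let $u$ be the Newtonian potential which solves $(n-1)\Delta u=-Q_1(h)$. Then $|u|+r|\nabla u|=O(r^{-\tau})$. Put
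\[
Z=\dot\Omega(h-u\delta)=\dot\Omega(h)+\nabla^2u\;\delta.
\]
This is a linearized curvature tensor with vanishing scalar part. We denote its Weyl and Ricci tensors by $W_Z$ and $Ric_Z$.

\medskip
\noindent{\bf Step 1.} We claim that $Z$ is square integrable and $\int_{\R^n}\tr Z^2=0$. The tensor $W_Z$ is the linearized Weyl tensor of $h$, so $W_Z=W+O(r^{-2-2\tau})$. It is square integrable because $4+4\tau>n$. The contracted Bianchi identities give
\[
\partial_i(Ric_Z)_{ij}=0,\qquad \partial_i\partial_l(W_Z)_{ijlm}=\frac{n-3}{n-2}\,\Delta(Ric_Z)_{jm}.
\]
By the Fourier transform there is a square integrable tensor $Y$ such that $Ric_Z-Y$ is harmonic. Its convolution with any test function tends to zero at infinity, because $h-u\delta$ does. Hence $Ric_Z=Y$, and $Z$ is square integrable.

The second Bianchi identity says that the Fourier transforms $\hat Z(\xi)$ and $\hat Z(-\xi)$ are divisible by $\xi$ in the first factor. Their product therefore vanishes, and Plancherel's formula gives $\int\tr Z^2=0$.

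\medskip
\noindent{\bf Step 2.} By \eqref{alg}, and since $\tr(ZH)=-2\langle Ric_Z,H\rangle$ for symmetric $H$,
\[
Q_2(h)=(n-2)(n-3)\big((\Delta u)^2-|\nabla^2u|^2\big)+4(n-3)\operatorname{div}\big(Ric_Z(\nabla u)\big)+\tr Z^2.
\]
Let $a(r)$ and $b(r)$ be the mean values over $S_r$ of $u_r^2$ and of $|\nabla u|^2-u_r^2$. The divergence theorem and an integration by parts on $S_r$ give
\begin{align*}
\int_{B_r}\big((\Delta u)^2-|\nabla^2u|^2\big)&=\int_{S_r}\Big(u_r\Delta u-\frac12\partial_r|\nabla u|^2\Big)\\
&=\omega_{n-1}r^{n-2}\big((n-1)a-(rb)'\big).
\end{align*}
With Lemma \ref{mass} and Step 1 we conclude that, as $r\to\infty$,
\begin{equation}\label{flux}
r^{n-2}\big((n-1)a-(rb)'\big)=4(n-1)m_2+o(1)+O\Big(\int_{S_r}|Z||\nabla u|\Big).
\end{equation}
Define
\[
D(\rho)=\int_\rho^\infty(a+b)\,dr,\qquad J(\rho)=(n-1)\int_\rho^\infty a\,dr+\rho\,b(\rho).
\]
Both are finite, and $rb\to0$. By the Cauchy-Schwarz inequality and Step 1,
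\[
\int_{\{r>\rho\}}r^{2-n}|Z||\nabla u|\,dx\le C\rho^{\frac{3-n}2}\|Z\|_{L^2(\{r>\rho\})}D(\rho)^{\frac12}=o(1)\,\rho^{\frac{3-n}2}D(\rho)^{\frac12}.
\]
Multiply \eqref{flux} by $r^{2-n}$ and integrate over $(\rho,\infty)$. With $M=\frac{4(n-1)}{n-3}m_2$ this yields
\[
J(\rho)=(M+o(1))\,\rho^{3-n}+o(1)\,\rho^{\frac{3-n}2}D(\rho)^{\frac12}.
\]
Now $D(\rho)\le J(\rho)+\int_\rho^\infty J(r)\,r^{-1}dr$, and $D$ is nonincreasing. Therefore $X=\rho^{n-3}D(\rho)$ satisfies $X\le\frac{n-2}{n-3}M+o(1)+o(1)\sqrt X$. It follows that
\begin{equation}\label{low}
0\le\limsup_{\rho\to\infty}\rho^{n-3}D(\rho)\le\frac{4(n-1)(n-2)}{(n-3)^2}\,m_2.
\end{equation}
This proves (i).

\medskip
\noindent{\bf Step 3.} Assume the hypotheses of (ii) and $m_2=0$. By \eqref{low} we have $\int_{B_{2\rho}\setminus B_\rho}|\nabla u|^2=o(\rho^2)$. Near infinity
\[
0\le R=-(n-1)\Delta u+O(r^{-2-2\tau}),
\]
and $2+2\tau>n/2$. Testing with a cutoff between $B_\rho$ and $B_{2\rho}$, we get
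\begin{equation}\label{small}
\int_{\{r\le\rho\}}R\,dV_g=o(\rho^{n/2}).
\end{equation}

The tensor $T=\frac12Rg-Ric$ is divergence-free, with trace $\frac{n-2}2R$. The condition $\sigma_2\ge0$ means $|Ric-\frac Rng|^2\le\frac{(n-2)^2}{4n(n-1)}R^2$. So the eigenvalues of $Ric-\frac Rng$ are at most $\frac{n-2}{2n}R$ in absolute value (compare \cite{GVW}). Near infinity this gives
\begin{equation}\label{pinch}
0\le T\le\frac2n(\tr_gT)\,g.
\end{equation}
We use the standard monotonicity argument for divergence-free tensors. For large $\rho$ let $I(\rho)=\int_{S_\rho}T(r\nabla^gr,\nu_g)\,dS_g$. The $g$-Hessian of $r^2/2$ is $g+O(r^{-\tau})$. Hence \eqref{pinch}, the divergence theorem and the coarea formula give
\begin{gather*}
I'(\rho)=(1+O(\rho^{-\tau}))\int_{S_\rho}\tr_gT\,dS_g,\\
0\le I(\rho)\le\frac{2\rho}n(1+O(\rho^{-\tau}))\int_{S_\rho}\tr_gT\,dS_g.
\end{gather*}
Thus $\rho I'\ge\frac n2(1-C\rho^{-\tau})I$. If $T$ did not have compact support, then $I$ would eventually be positive, and so $I\ge c\rho^{n/2}$ with $c>0$. But \eqref{small} implies $I=o(\rho^{n/2})$. Therefore $g$ is Ricci flat outside a compact set.

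In harmonic coordinates a Ricci flat AF end has every order less than $n-2$ \cite[Section 3]{Bar}, so the ADM mass is defined. It is a constant multiple of $\lim_{\rho\to\infty}\int_{S_\rho}T(x,\nu)\,dS$ \cite{MT}, and hence it is zero. The equality case of the Riemannian positive mass theorem, as stated in the introduction, shows that $(\cM,g)$ is Euclidean. \qed

\section{Application to the ADM mass}

\noindent{\it Proof of Theorem \ref{thm4}.} Let $k=2$, $\iota=\operatorname{sign}\alpha$, $Q=Q_1+\iota Q_2$ and $\cA=\{1\le r\le2\}$. Choose a smooth radial function $u$ with $u=-r^2$ for $r\le1$ and $u=-r^{2-n}-r^{1-n}$ for $r\ge2$. There is a compact annulus $K$ in the interior of $\cA$ outside which $-\Delta u\ge c(1+r)^{-n-1}$, with $c>0$. For small $t>0$ the tensor $\gamma=tu\delta$ thus satisfies
\[
Q(\gamma)\ge ct(1+r)^{-n-1}\quad\text{outside }K,\qquad Q(\gamma)\ge-Ct\quad\text{on }K.
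\]
On $\cA$ we have $Q(\gamma+v\delta)=Q(\gamma)-\langle E,\nabla^2v\rangle+O(|\nabla^2v|^2)$ with $E=(n-1)\delta+O(t)$.

Apply Lemma \ref{corr} with $f=c_1\zeta^3$, where $\zeta$ is a radial cutoff equal to $1$ on $K$. Then apply Lemma \ref{wave} to $\gamma+v_s\delta$, with $\iota\chi$ in place of $\chi$. If $c_1$ is small, independently of $t$, the resulting metric $g$ satisfies
\[
\e^{-1}R+\iota\e^{-2}L_2\ge Q(\gamma)+\tfrac12f-O(\kappa)-o(1)\quad\text{on }\cA.
\]
This is positive if $t$, $\kappa$ and $\e$ are chosen small in this order. Outside $\cA$ we set $g=\delta+\e\gamma$. There the left-hand side equals $Q(\gamma)+O(\e(1+r)^{2-2n})$, which is positive and integrable for small $\e$. The ADM mass is $-\frac{n-2}2\e t<0$. So the metric $|\alpha|\e\,g$ has the required properties. \qed

\section{Further problems}

For $k=2$, Theorems \ref{thm1} and \ref{thm3} show that the conditions $R\ge0$, $\sigma_2\ge0$ give a positive mass theorem with rigidity, whereas the conditions $R\ge0$, $L_2\ge0$ do not. Our arguments leave the following questions open.

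\medskip
\noindent{\bf Problem 1.} {\it Does \eqref{Pen} hold for $k=2$ and an outer minimizing horizon when $R\ge0$ and $\sigma_2\ge0$?}

\medskip
\noindent{\bf Problem 2.} {\it Is $m_k\ge0$ for $k\ge3$ when the first $k$ elementary symmetric functions of the Schouten tensor are nonnegative?}

\medskip
The Bernstein problem for graphs with $L_2=0$, raised in \cite[Section 8]{GWW}, is also not affected by our examples.

\begin{thebibliography}{99}

\bibitem{ART} F. Aliouane, L. Rifford and M. Theilli\`ere, Almost prescribing scalar curvature by mixed convex integration, arXiv:2505.08384.

\bibitem{BH} C. B\"ar and B. Hanke, Local flexibility for open partial differential relations, arXiv:1809.05703.

\bibitem{Bar} R. Bartnik, The mass of an asymptotically flat manifold, Comm. Pure Appl. Math. 39 (1986), 661--693.

\bibitem{BW} S. Brendle and Y. Wang, A dimension descent scheme for the positive mass theorem in arbitrary dimension, preprint, 2026.

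\bibitem{GWW} Y. Ge, G. Wang and J. Wu, A new mass for asymptotically flat manifolds, Adv. Math. 266 (2014), 84--119; arXiv:1211.3645.

\bibitem{GWW2} Y. Ge, G. Wang and J. Wu, The Gauss-Bonnet-Chern mass of conformally flat manifolds, Int. Math. Res. Not. (2014); arXiv:1212.3213.

\bibitem{GVW} P. Guan, J. Viaclovsky and G. Wang, Some properties of the Schouten tensor and applications to conformal geometry, Trans. Amer. Math. Soc. 355 (2003), 925--933.

\bibitem{Lab} M.-L. Labbi, Variational properties of the Gauss-Bonnet curvatures, Calc. Var. Partial Differential Equations 32 (2008), 175--189.

\bibitem{Lam} M.-K. G. Lam, The graph cases of the Riemannian positive mass and Penrose inequalities in all dimensions, arXiv:1010.4256.

\bibitem{LWX} H. Li, Y. Wei and C. Xiong, The Gauss-Bonnet-Chern mass for graphic manifolds, arXiv:1304.6561.

\bibitem{LN} Y. Y. Li and L. Nguyen, A generalized mass involving higher order symmetric function of the curvature tensor, arXiv:1211.3676.

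\bibitem{Loh} J. Lohkamp, Scalar curvature and hammocks, Math. Ann. 313 (1999), 385--407.

\bibitem{Lov} D. Lovelock, The Einstein tensor and its generalizations, J. Math. Phys. 12 (1971), 498--501.

\bibitem{MT} P. Miao and L.-F. Tam, Evaluation of the ADM mass and center of mass via the Ricci tensor, Proc. Amer. Math. Soc. 144 (2016), 753--761.

\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954), 383--396.

\bibitem{SY} R. Schoen and S.-T. Yau, On the proof of the positive mass conjecture in general relativity, Comm. Math. Phys. 65 (1979), 45--76.

\bibitem{SY2} R. Schoen and S.-T. Yau, Positive scalar curvature and minimal hypersurface singularities, Surveys in Differential Geometry 24, International Press, 2022.

\bibitem{dSG} A. de Sousa and F. Gir\~ao, The Gauss-Bonnet-Chern mass of higher codimension graphical manifolds, arXiv:1509.00456.

\bibitem{WW} G. Wang and W. Wei, A new boundary mass for asymptotically flat half-manifolds, arXiv:2606.23378.

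\bibitem{Wit} E. Witten, A new proof of the positive energy theorem, Comm. Math. Phys. 80 (1981), 381--402.

\end{thebibliography}

\end{document}
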